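\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cO}{{\cal O}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cW}{{\cal W}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gz}{\mathfrak{z}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\Sw}{\on{Sw}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\rk}{\on{rk}}
\newcommand{\tr}{\on{tr}}
\renewcommand{\H}{\on{H}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newtheorem{Lm}{Lemma}
\newtheorem{Pp}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{lm}{Lemma}[section]
\newtheorem*{MTh}{Main Theorem}
\theoremstyle{remark}
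\newtheorem*{Rems}{Remarks}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\begin{document}
\title{The Deligne--Simpson problem for $\ell$-adic sheaves\\ via the Rankin--Selberg method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine which collections of local monodromies belong to an irreducible $\ell$-adic local system on a curve over $\bar{\mathbb F}_p$ that can be defined over a finite field. The ramification may be wild, the Jordan blocks are prescribed exactly, and there is no assumption on the eigenvalues or on $p$. The criterion is stated in terms of degrees of Rankin--Selberg $L$-functions. Both its necessity and its sufficiency come from a mass formula, in which a local system is weighted by the inverse scalar square of its automorphic form.
\end{abstract}

\section*{Introduction}

0.1. The subject of this paper is the $\ell$-adic form of the Deligne--Simpson problem. Classically, one is given conjugacy classes in $\GL_n(\CC)$ and asks for an irreducible tuple of matrices from these classes with product $1$. Simpson and Kostov studied generic eigenvalues (cf. \cite{Ko}), and Katz \cite{K2} settled the rigid case. Crawley-Boevey \cite{CB} decided when a tuple, possibly reducible, exists in the closures of the classes, and conjectured the answer to the original question. The sufficiency of his condition was proved in \cite{CBS}. Its necessity was proved only in 2025, by Crawley-Boevey and Hubery \cite{CBH} and by Shu \cite{Sh}.

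In characteristic $p$ a conjugacy class is replaced by a representation of an inertia group, and one has no presentation of the fundamental group to work with. The Katz--Gabber theorem \cite{K1} globalizes one such representation at the price of a second, tamely ramified point. The automorphic globalizations of \cite{HL,GL} also use auxiliary places. Deligne and Arinkin (cf. \cite{A}) added the Fourier transform to Katz's algorithm for rigid objects, and Yu \cite{Y} counted tame local systems with generic regular semisimple monodromy. For the parallel question on irregular connections see \cite{JY}. We know of no general criterion in the literature for wild $\ell$-adic sheaves.

\medskip\noindent
0.2. Let $X$ be a smooth projective connected curve of genus $g$ over $\bar{\mathbb F}_p$, and let $\ell\ne p$. A \emph{local system} is a smooth $\Qlb$-sheaf on some dense open subset $j:U\hookrightarrow X$. Unless stated otherwise, we require that it can be defined over a finite field.

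Our starting point is the formula for the scalar product of automorphic forms that Lysenko geometrised in \cite{Ly}. If $E$ is irreducible and defined over $\Fq$, the scalar square of the normalized cusp form attached to $E$ is an elementary multiple of
$$
\Delta_q(E)=\det(1-q^{-1}\Fr,\ \H^1(X,j_*\End E)).
$$
In \cite{Ly} this number is explained by letting $E$ move in its universal deformation. Here we let $E$ run through all local systems with given local monodromy, and calculate the sum of the numbers $\Delta_q(E)^{-1}$.

\medskip\noindent
0.3. A \emph{datum} $V$ of rank $n$ is a collection of $n$-dimensional quasi-unipotent representations $V_x$ of the inertia groups $I_x$, $x\in X$, almost all trivial. It is \emph{admissible} if $(\det V_x)$ is the monodromy of a local system of rank one. Writing $a$ for the Artin conductor, put
$$
V\cdot W=\sum_x a(V_x\otimes W_x^*)+(2g-2)\rk V\rk W,\qquad d(V)=1+\tfrac12V^2 .
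$$
For the data of two local systems, $V\cdot W$ is the degree of their Rankin--Selberg $L$-function. Our Main Theorem (Sect.~5.1) says that \emph{an admissible datum $V$ is the monodromy of an irreducible local system if and only if every irreducible local system $E$ with monodromy different from $V$ satisfies}
$$
V\cdot E\ge0\ \ \mbox{\it if }\ E^2=-2,\qquad\quad V\cdot E\ge2\ \ \mbox{\it if }\ E^2=0\ \mbox{\it and }\ V^2\ge0 .
$$
\emph{In this case the sum of $\Delta_q^{-1}$ over the solutions defined over $\Fq$ is $q^{d(V)}(1+O(q^{-1}))$.} The proof turns the criterion into a finite algorithm.

The statement has the shape of Saint-Donat's criterion \cite{SD} for a linear system on a K3 surface to contain an irreducible curve. Rigid local systems play the part of $(-2)$-curves, and those with $E^2=0$ the part of elliptic curves.

\medskip\noindent
0.4. We calculate the Whittaker coefficient of a Poincar\'e series in two ways. It is familiar that a large level kills many Kloosterman terms in such a formula (cf. \cite{Bl}). We need the exact threshold. The local functional equation for $\GL(n)\times\GL(m)$ turns the local terms into averages of $\gamma$-factors. For a suitable test function, all nontrivial terms disappear as soon as $V$ lies in a certain explicit cone, apart from multiples of isotropic data. Outside this cone the Fourier transform lowers the rank.

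The necessity of the inequality $V\cdot E\ge2$ is the analogue of the results of \cite{CBH,Sh}, but our proof is of a different nature. The mass formula shows that the local systems with a given isotropic datum provide so many orthogonal trace functions that no room is left for the trace function of a solution.

\medskip\noindent
0.5. Sect.~1 studies the form $V\cdot W$. The local test functions are constructed in Sect.~2, using a calculation postponed to Appendix~A. Sect.~3 contains the mass formula and Sect.~4 the reduction by Fourier transform. Main Theorem is proved in Sect.~5.

We fix an isomorphism $\Qlb\simeq\CC$. We use freely Deligne's theory of weights, the local Langlands correspondence \cite{LRS}, and the global one \cite{Laf}, including temperedness and compatibility at all places.

\section{Monodromy data}

1.1 Let $I$ be one of the groups $I_x$, and let $I^y$, $y>0$, be its ramification subgroups. All representations of $I$ are quasi-unipotent. Each is a direct sum of \emph{Jordan blocks} $\rho\otimes J_a$, where $\rho$ is irreducible of finite image and $J_a$ is unipotent and indecomposable of dimension $a$. We have
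\begin{equation}\label{cond}
\begin{aligned}
a(V\otimes W^*)&=\Sw(V\otimes W^*)+\dim V\dim W-\dim\Hom_I(W,V),\\
\Sw(V\otimes W^*)&=\int_0^\infty\big(\dim V\dim W-\dim\Hom_{I^y}(W,V)\big)\,dy .
\end{aligned}
\end{equation}
By constituents we mean Jordan--H\"older factors. Put
$$
\<V,W\>=\frac{a(V\otimes W^*)}{\dim V\dim W},\qquad \mu(V)=\min_\rho\<\rho,V\>,
$$
where $\rho$ runs through the constituents of $V$. The next lemma rests on the well-known ultrametric behaviour of conductors of pairs (cf. \cite{BH}).

\begin{Lm}\label{tree}
Let $V,W$ have dimensions $n,m$, and let $k_\rho,t_\rho$ be the multiplicities of $\rho$ as a constituent of $V,W$.

\noindent 1) Unless $t_\rho/m=k_\rho/n$ for all $\rho$, there is $\rho$ with $t_\rho/m<k_\rho/n$ and $\Sw(\rho\otimes W^*)/m\ge\Sw(\rho\otimes V^*)/n$.

\noindent 2) If $m=n-1$ and all constituents of $V$ are characters, there is $\rho$ with $t_\rho<k_\rho$ and $\Sw(\rho\otimes W^*)\ge\Sw(\rho\otimes V^*)$.

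\noindent 3) We have $\<V,W\>\ge\mu(V)$.
\end{Lm}
\begin{proof}
Put two irreducible representations in the same $y$-class if their restrictions to $I^y$ have a common constituent. These partitions become coarser as $y$ grows. For large $y$ all constituents of $V\oplus W$ lie in one class. Add the partition into singletons as the finest one. For a class $B$ let $W_B$ be the sum of the constituents of $W$ lying in $B$. By Clifford's theorem,
$$
\frac{\Sw(\rho\otimes W^*)}{\dim\rho}=\int_0^\infty(m-c_B\dim W_B)\,dy,
$$
where $B$ is the $y$-class of $\rho$, the number $c_B>0$ depends only on $y$ and $B$, and $c_B=1$ if $B$ contains a character.

1) In the coarsest partition for which the differences $\dim V_B/n-\dim W_B/m$ do not all vanish, pick a class where the difference is positive. Descend through subclasses with positive difference to a singleton $\{\rho\}$. The difference is then nonnegative for all classes containing $\rho$.

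2) Descend in the same way through classes with $\dim V_B\ge\dim W_B+1$.

3) By (\ref{cond}) we may assume $W$ irreducible, and not a constituent of $V$. Pick a constituent $\rho$ of $V$ in the smallest class containing $W$ that contains one. The integral formula gives $\<\rho,V\>\le\<W,V\>$.
\end{proof}

Call an irreducible representation \emph{minimal} if no twist by a character lowers its slope.

\begin{Lm}\label{slope}
Let $\rho$ be minimal, of dimension $r\ge2$ and slope $s$. Let $V$ have slopes $s_1,\ldots,s_n$, and assume $\<\rho,V\>\le2$. Then
$$
n\<\rho,V\>>\sum_i\max(1,s_i),
$$
unless $r=2$, $V=\rho^{\oplus n/2}$, $s\in\{\frac12,\frac32,\frac52\}$ and $\<\rho,\rho\>=\frac34+\frac s2$. In this exceptional case the two sides are equal if $\<\rho,V\><2$.
\end{Lm}
\begin{proof}
By (\cite{BH}, Theorem AS), $\Sw(\rho\otimes W^*)\ge\frac s2\,r\dim W$ for all $W$. Besides, $s\notin\ZZ$. Indeed, in the notation of (\cite{BH}, 2.3) the minimal element $\alpha$ has degree $d_\alpha>1$. It is totally ramified because $\rho$ is irreducible on inertia, so $d_\alpha$ is the denominator of $s$. Thus $s$ is at distance at least $1/r$ from $\ZZ$.

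For $W$ irreducible of slope $s'$ we get $\<\rho,W\>=1+\max(s,s')$ if $s'\ne s$, and $\<\rho,W\>\ge1+s/2$ if $W\ne\rho$. Also $\<\rho,\rho\>\ge1-r^{-2}+s/2$. If $s>2$, these bounds are at least $2$. If $s<2$, they give $\<\rho,W\>\ge\max(1,s')$. In either case equality requires $W=\rho$, $r=2$ and one of the listed slopes. Now sum over the constituents of $V$, noting that a nontrivial Jordan block of type $\rho$ increases $\<\rho,V\>$.
\end{proof}

We call $V$ \emph{special} if it is a twist of one of these exceptions by a character.

\medskip\noindent
1.2 Let $\Lambda$ be the group of formal differences of data, with addition given by direct sum. A datum is admissible if and only if the prime-to-$p$ parts of the $\det V_x$, viewed as characters of $\prod_{l\ne p}\ZZ_l(1)$, have product $1$. This condition defines a subgroup $\Lambda_0\subset\Lambda$. An admissible datum is \emph{primitive} if it is not a proper multiple of an element of $\Lambda_0$.

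We use the same letter for a local system and its datum, which is admissible. By the Euler--Poincar\'e formula, $E\cdot E'=-\chi(X,j_*(E\otimes E'^*))$. So, if $E,E'$ are irreducible and not isomorphic, then
$$
E\cdot E'=\dim\H^1(X,j_*(E\otimes E'^*))\ge0,\qquad 2d(E)=\dim\H^1(X,j_*\End E).
$$
The last space is symplectic, so $d(E)$ is an integer.

The matrix $\dim\Hom_I(J_a,J_b)=\min(a,b)$ is positive definite. By (\ref{cond}), the form $V\cdot W$ is therefore negative definite on elements of rank zero. We refer to the following consequences as the \emph{index theorem}. If $V,W$ have positive rank and nonnegative squares, then $V\cdot W\ge\sqrt{V^2W^2}$, with equality only if they are proportional. If $V^2>0$, the form is negative definite on $V^\perp$.

A \emph{root} is an element of $\Lambda_0$ of rank zero which is $\rho\otimes(J_{a+1}+J_{a-1}-2J_a)$ at one point $x$ and zero elsewhere ($a\ge1$, $J_0=0$). Its product with $W\in\Lambda$ is the multiplicity of $\rho\otimes J_a$ in $W_x$. In particular, its square is $-2$. We say that $V'$ is a \emph{degeneration} of $V$ if $V-V'$ is a (possibly empty) sum of roots. This means that the constituents agree and the Jordan types of $V'$ are dominated by those of $V$.

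\begin{Def}
An admissible datum $V$ is \emph{terminal} if $\sum_x\mu(V_x)\ge2-2g$.
\end{Def}

For $g\ge1$ this always holds. By 3) of Lemma~\ref{tree}, a terminal datum has nonnegative product with all data. It also has nonnegative product with all roots. The next argument follows \cite{SD}.

\begin{Lm}\label{num}
Let $V$ be terminal. Let $E$ be a semisimple local system whose datum is a degeneration of $V$, other than an irreducible one with datum $V$. Let $E_j$ be its distinct irreducible constituents. Assume that either $V^2=0$ and $V$ is primitive, or $V^2>0$ and $V\cdot E_j\ne1$ whenever $E_j^2=0$. Then $\sum_jd(E_j)\le d(V)-1$.
\end{Lm}
\begin{proof}
Let $E_1,\ldots,E_s$ be the constituents with $E_j^2\ge0$. The others have $d(E_j)=0$. Since $d(V)\ge1$, we may assume $s\ge1$. Put $M=E_1+\ldots+E_s$ and $Z=V-M$. Then $Z$ is a sum of roots and of constituents of $E$, so $V\cdot Z\ge0$ and $M\cdot Z\ge0$.

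If $V^2=0$ then $V\cdot E_1=0$. So $E_1$ is proportional to $V$, hence has datum $V$, which is excluded. Let $V^2>0$. If $M^2=0$, all $E_j$ with $j\le s$ are isotropic and $V\cdot E_j\ge2$. Then $V^2\ge V\cdot M\ge2s$, as required.

Let $M^2>0$. Join $i$ and $j$ when $E_i\cdot E_j>0$. Two vertices are not joined exactly when they are isotropic and proportional, so the graph is complete multipartite and connected. Hence the integers
$$
d(M)-\sum_jd(E_j)=\sum_{i<j\le s}E_i\cdot E_j-(s-1),\qquad d(V)-d(M)=\tfrac12(V\cdot Z+M\cdot Z)
$$
are nonnegative. Suppose both vanish. Then $Z\in V^\perp$ and $Z^2=0$, so $Z=0$ and $s\ge2$. The graph is a star, with $E_i\cdot E_j=1$ on its edges. Some leaf $E_j$ is isotropic: for $s>2$ the leaves are not joined, and for $s=2$ we have $E_1^2E_2^2\le1$. For this leaf $V\cdot E_j=1$, a contradiction.
\end{proof}

\section{Local test functions}

2.1 Let $F$ be a local field of characteristic $p$ with valuation $v$, ring of integers $\cO$, uniformizer $\varpi$ and residue field $\Fq$. Let $\psi$ be an additive character of conductor $\cO$. Let $N\subset P\subset G=\GL_n(F)$ be the upper unipotent and the mirabolic subgroups. View $\psi$ as a generic character of $N$, and give volume $1$ to the $\cO$-points of each group.

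For $\pi$ tempered, $[W,W']=\int_{N\backslash P}W\overline{W'}$ is a $G$-invariant scalar product on the Whittaker model \cite{Be}. For $f\in C_c^\infty(N\backslash G,\psi)$ put
$$
W_{f,\pi}=\sum_W\Big(\int_{N\backslash G}f\,\overline W\Big)W,
$$
the sum over an orthonormal basis. The \emph{basic function} is the right $\GL_n(\cO)$-invariant function $f$ with support $N\GL_n(\cO)$ and $f(1)=1$.

Fix an $n$-dimensional representation $V$ of inertia, with distinct constituents $\rho_i$ of multiplicities $k_i$. Assume that each $\rho_i$ extends to a unitary representation of the Weil group, and fix such extensions. Let $\mathfrak s$ be the Bernstein component whose semisimplified parameters are $\oplus_{i,a}\,\rho_i\otimes\chi_{x_{ia}}$. Here $1\le a\le k_i$, and $\chi_x$ is unramified with $\chi_x(\varpi)=x$. The centre of $\mathfrak s$ is the ring of Laurent polynomials symmetric in each group of variables $x_i$.

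The tempered $\pi$ in $\mathfrak s$ form finitely many families, indexed by the representations $V'$ with the same semisimplification as $V$. A Jordan block of length $a$ in $V'$ gives a string $zq^{(a-1)/2},\ldots,zq^{(1-a)/2}$ of coordinates, with $|z|=1$. View the numbers $z$ attached to isomorphic blocks as the eigenvalues of a Haar distributed unitary matrix. This defines a probability measure $dz$ on the family. Put $\gz=\End_I(V')$, so that $L(1,\End\pi)^{-1}=\det(1-q^{-1}\Fr,\gz)$. Let $\gz_-\subset\gz$ be the part of negative weight.

We use three forms of the Plancherel formula. For a constant multiple $d\pi$ of the Plancherel measure,
\begin{gather}
f(g)=\int W_{f,\pi}(g)\,d\pi,\label{P1}\\
d\pi=(1-q^{-n})\,q^{a(\End V')/2}\,L(1,\End\pi)\det(1-\Fr,\gz_-)\,dz\quad\mbox{on the family }V',\label{P2}\\
\int_{\mathfrak s}\prod_i\varphi_i(x_i)\,d\pi=\mbox{const}\cdot\prod_i\ell_q(\varphi_i).\label{P3}
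\end{gather}
In (\ref{P3}) the $\varphi_i$ are symmetric Laurent polynomials, and $\ell_q$ is the constant term functional of Appendix~A.

Formula (\ref{P1}) is the Whittaker form of Harish-Chandra's formula (cf. \cite{BP}, 2.14). It follows from the latter, in any characteristic, by averaging over the groups $H_r\cap N$ below. Formula (\ref{P2}) is the expression of the Plancherel density as the absolute value of the regularized factor $\gamma(0,\pi\times\pi^\vee)$ (\cite{BHK1,AP}, cf. \cite{HII}). Its constant is read off from the basic function.

For (\ref{P3}), the theory of types \cite{BK,BHK2} identifies $d\pi$ on $\mathfrak s$, up to a constant, with the Plancherel measure of a product of Iwahori--Hecke algebras $H(k_i,q)$. A tempered module contains the sign character of the finite Hecke algebra exactly once. So the integral of $\varphi_i$ is the canonical trace of $\varphi_ie_{\rm sign}$. The standard isomorphism $H(k,q)\simeq H(k,q^{-1})$ exchanges the sign and trivial idempotents. Thus (\ref{P3}) is Macdonald's spherical Plancherel formula \cite{M}, viewed as an identity of rational functions, with $q^{-1}$ replaced by $q$.

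\medskip\noindent
2.2 The following construction is due to Rodier and Howe (cf. \cite{R}).

\begin{Lm}\label{howe}
There is $f_1\in C^\infty_c(N\backslash G,\psi)$ with the following property. For tempered $\pi$ in $\mathfrak s$ the function $W_\pi=W_{f_1,\pi}$ satisfies $W_\pi(1)=1$. Its restriction to $P$ is independent of $\pi$, has compact support modulo $N$, and is supported on $|\det|=1$.
\end{Lm}
\begin{proof}
Let $H_r$ be the group of matrices $1+y$ with $v(y_{ij})\ge r(1+2i-2j)$, with the character $\psi_r(1+y)=\psi(\sum y_{i,i+1})$. Let $W$ be a $\psi_r$-eigenvector and $W(p)\ne0$, $p\in P$. Equivariance under the last column of $H_r\cap N$ shows that row $n-1$ of $p$ agrees, apart from its last entry, with that of an element of $H_r\cap P$. By induction $p\in N(H_r\cap P)$. So $W|_P$ is $W(1)$ times a fixed function, and the eigenspace has dimension at most one.

The lower triangular part of $H_r$ lies in $1+\varpi^rM_n(\cO)$. So if $W$ is fixed by the latter group, its $\psi$-average over $H_r\cap N$ is an eigenvector with the same value at $1$. By compactness and continuity of Jacquet integrals, for large $r$ every tempered $\pi$ in $\mathfrak s$ contains such a $W$ with $W(1)\ne0$. Take for $f_1$ a suitable multiple of the function $uy\mapsto\psi(u)\psi_r(y)$ on $NH_r$.
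\end{proof}

Let $\lambda_i$ be the Jordan type of $V$ at $\rho_i$, and let $b_i$ be its number of parts. Put $h=\prod_ih_{\lambda_i}(x_i)$, with $h_\lambda$ as in Appendix~A. View $h$ as an element of the Bernstein centre that vanishes outside $\mathfrak s$. By Lemma~\ref{values}, as $q$ varies,
\begin{equation}\label{hval}
h(\pi)L(1,\End\pi)=\begin{cases}1&\mbox{on the family }V,\\ O(1)&\mbox{on the degenerations of }V,\\ 0&\mbox{on the other families.}\end{cases}
\end{equation}
Our test function is $f=(h\varphi)f_1$. Here $\varphi=1$, except that for trivial $V$ we also allow $\varphi=\tr x$, $\tr x^{-1}$ and $\tr x\tr x^{-1}$. We have $W_{f,\pi}=h(\pi)\varphi(\pi)W_\pi$.

Let $\varphi=1$. Then $f$ is supported on $|\det|=1$, because $h$ is invariant under unramified twists. The subgroup $\cO^*$ of the centre acts on $f$ by $\det V$. Besides,
\begin{equation}\label{f1}
f(1)=(1-q^{-n})\,q^{a(\End V)/2}(1+O(q^{-1})).
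\end{equation}
Indeed, a proper degeneration lowers $a(\End V)$ by at least $2$, and the terms of size $q^{-1/2}$ in $\det(1-\Fr,\gz_-)$ have mean zero.

\medskip\noindent
2.3 For $0<m<n$ and $g\in\GL_m(F)$ put $w(g)=\left(\begin{smallmatrix}0&1_{n-m}\\ g&0\end{smallmatrix}\right)$. Fix $c\in F^*$ and $u\in N$. Put $\kappa=-v(c)$ and $\Phi(g)=f(c\,w(g)u)$.

\begin{Pp}\label{support}
Assume $\Phi\ne0$.

\noindent 1) Let $\varphi=1$ or $\tr x$. Then $\kappa\ge m\mu(V)$. If equality holds, then $\<V,V\>=\mu(V)$, the class $V_0=\frac mnV$ is a representation, and $\Phi(zg)=\det V_0(z)\Phi(g)$ for $z\in\cO^*$.

\noindent 2) Let $\varphi=1$ and $m=n-1$. If $V$ is special, or all its constituents are characters, then $\kappa\ge n\mu(V)$.

\noindent 3) For the two remaining $\varphi$, the conclusion of 1) holds if $m<n-1$, and $\kappa\ge-1$ if $m=n-1$.
\end{Pp}
\begin{proof}
{\bf Step 1.} Let $\tau$ be an irreducible generic representation of $\GL_m(F)$, and let $W'$ lie in its $\psi^{-1}$-Whittaker model. The functional equation (\cite{JPSS2}, 2.7) gives, for $\on{Re}s\ll0$,
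$$
\int_{N_m\backslash\GL_m}W_\pi(w(g)u)\,W'(g)\,|\det g|^{s-1+\frac{n-m}2}dg=\pm\gamma(s,\pi\times\tau,\psi)\,\Psi,
$$
where
$$
\Psi=\int_{N_m\backslash\GL_m}\int W_\pi\left(\left(\begin{smallmatrix}g&0&0\\ y&1_{n-m-1}&0\\0&0&1\end{smallmatrix}\right)u\right)W'(g)\,|\det g|^{s-\frac{n-m}2}dy\,dg .
$$
The sign depends only on $\tau$ and $n$. By Lemma~\ref{howe}, $\Psi$ depends neither on $\pi$ nor on $s$.

Let $T$ be the dual of the semisimplified parameter of $\tau$, restricted to inertia. Let $t_i$ be the multiplicity of $\rho_i$ in $T$, and put
$$
r_i=\Sw(\rho_i\otimes T^*)+(m-\kappa)\dim\rho_i .
$$
The $\gamma$-factor depends only on semisimplified parameters. Writing it out, and denoting by $\omega_\pi$ the central character, we get
$$
\omega_\pi(c)\,\gamma(s,\pi\times\tau,\psi)=C(s)\prod_{i,a}\Big(x_{ia}^{r_i}\prod_{b=1}^{t_i}\frac{x_{ia}-qy_{ib}}{x_{ia}-y_{ib}}\Big).
$$
Here $C(s)$ is independent of $\pi$, and the $y_{ib}$ are constant multiples of $q^s$.

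Integrate against $h\varphi\,d\pi$, one power of $q^s$ at a time, and apply (\ref{P1}) and (\ref{P3}). Call $\tau$ \emph{relevant} if $\Phi$ pairs nontrivially with its Whittaker model. For relevant $\tau$, Lemma~\ref{vanish} applies to each $i$. If $\varphi=1$ or $\tr x$, it gives
\begin{equation}\label{star}
\kappa\dim\rho_i\ge\Sw(\rho_i\otimes T^*)+m\dim\rho_i-t_ib_i/k_i\qquad\mbox{whenever }t_i<k_i .
\end{equation}
The function $\Phi$ has compact support modulo $N_m$. Such a function is determined by its pairings with all $W'$ (\cite{JPSS1}, 3.2). In particular, a relevant $\tau$ exists.

\smallskip\noindent
{\bf Step 2.} We prove 1). Note that $a(\rho_i\otimes V^*)=\Sw(\rho_i\otimes V^*)+n\dim\rho_i-b_i$. If $T$ is not proportional to the semisimplification of $V$, apply (\ref{star}) to the constituent given by 1) of Lemma~\ref{tree}. We get $\kappa>m\<\rho_i,V\>\ge m\mu(V)$. If $T$ is proportional to it, (\ref{star}) reads $\kappa\ge m\<\rho_i,V\>$ for every $i$.

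Suppose $\kappa=m\mu(V)$. Then every relevant $\tau$ is of the second kind, each $\rho_i$ attains $\mu(V)$, and (\ref{star}) is an equality for all $i$. By Lemma~\ref{vanish}, the parts of $\lambda_i$ are equal and $mb_i/n\in\ZZ$. So $V_0$ is a representation and $\<V,V\>=\mu(V)$. Every relevant $\tau$ has central character $(\det V_0)^{-1}$ on $\cO^*$, which gives the last assertion.

\smallskip\noindent
{\bf Step 3.} We prove 2). If the constituents are characters, use 2) of Lemma~\ref{tree} in (\ref{star}). We get $\kappa>a(\rho_i\otimes V^*)-1$, so $\kappa\ge a(\rho_i\otimes V^*)\ge n\mu(V)$.

If $V=\rho^{\oplus n/2}$ is special, (\ref{star}) reads $2\kappa\ge a(\rho\otimes T^*)$. Twisting $\rho$ and $T$ together, assume $\rho$ minimal of slope $s$. Some constituent of $T$ has odd dimension, hence slope different from $s$. For this constituent $\<\rho,\cdot\>\ge1+s=2\mu(V)-\frac12$, and for the others $\<\rho,\cdot\>\ge\mu(V)$. So $\kappa\ge n\mu(V)-\frac12$. It remains to note that $n\mu(V)\in\ZZ$.

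In case 3) there is one constituent, and $\lambda$ has one column. Lemma~\ref{vanish} with $\epsilon=1$ gives $t'\le t_1\le m$ with $(n-t')(r_1-t')\le1$. Since $r_1=a(T)+t_1-\kappa$, we get $a(T)-\kappa\le1/(n-m)$. For $m=n-1$ this gives $\kappa\ge-1$. For $m<n-1$ it gives $\kappa\ge0$, with equality only if $T$ is trivial.
\end{proof}

\section{The mass formula}

3.1 Let $V$ be an admissible datum of rank $n$, trivial outside a finite set $S$. From now on $q$ runs through the powers of a sufficiently divisible power $q_0$ of $p$. In particular, $X$ and the points of $S$ are defined over $\Fq$, and the $V_x$ satisfy the assumption of Sect.~2.1. Implied constants do not depend on $q$.

Denote by $\cS(V)$ the set of isomorphism classes of irreducible local systems with datum $V$. Let $\cS_q(V)$ be the subset of classes fixed by the Frobenius of $\Fq$. Their members are given Weil structures of weight zero.

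Let $K$ be the function field over $\Fq$ and $\A$ its ring of adeles, and write now $G=\GL_n$. Choose an idele $\alpha$ of degree $2g-2$ and a character $\psi=\prod\psi_v$ of $\A/\alpha K$ such that each $\psi_v$ has conductor $\cO_v$. Put $\theta=\on{diag}(\alpha^{n-1},\ldots,\alpha,1)$ and $\Gamma=\theta G(K)\theta^{-1}$. Let $N_\Gamma=\Gamma\cap N(\A)$, and let $\nu$ be its covolume.

Let $f=\prod f_v$, with $f_v$ as in Sect.~2.2 at finitely many rational places and basic elsewhere. Assume $f$ is supported in degree zero. Put
$$
P_f(g)=\sum_{\gamma\in N_\Gamma\backslash\Gamma}f(\gamma g),\qquad \cW(f)=\nu^{-1}\int_{N_\Gamma\backslash N(\A)}P_f(u)\psi^{-1}(u)\,du .
$$
Consider the Weil sheaves $E$ of rank $n$ that are sums of irreducible Weil sheaves of weight zero. Twisting the summands by unitary constant characters, we divide them into \emph{families}. Let $dE$ be the Haar probability measure on each family, and let $\pi_v$ correspond to $E$ at $v$.

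\begin{Pp}\label{spectral}
We have
$$
\cW(f)=q^{-n^2(g-1)}\int\omega(E)\prod_v(1-q_v^{-n})L(1,\End\pi_v)\,W_{f_v,\pi_v}(1)\;dE .
$$
Here $\omega(E)=(1-q^{-1})/\Delta_q(E)$ if $E$ is geometrically irreducible. In general $\omega(E)$ is independent of $f$ and is bounded in terms of $n$, $g$ and the conductor of $E$. The factor at a basic $f_v$ is $1$ if $\pi_v$ is unramified and $0$ otherwise.
\end{Pp}
\begin{proof}
The function $P_f$ has compact support, and we use its spectral decomposition \cite{MW}. Let $E$ be geometrically irreducible, and let $\phi$ be a corresponding cusp form with Whittaker coefficient $\prod W_v$. Its scalar square is calculated as in (\cite{Ly}, 0.3).

Namely, let $G(\A)^d$ be the set of elements with determinant of degree $d$. Consider the number of rows $\xi\in K^n$ with $\xi\theta^{-1}y$ integral, where $y\in G(\A)^d$ is in the support of $\phi$. By Riemann--Roch it is $q^{d-n^2(g-1)}$ for large $d$. By unfolding, $(q^{d-n^2(g-1)}-1)\int_{\Gamma\backslash G(\A)^d}|\phi|^2$ is $\nu$ times the coefficient of $q^{-ds}$ in
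$$
\prod_v\int_{N\backslash G}|W_v(y)|^2\,1_{\cO_v^n}(e_ny)\,|\det y|^s\,dy .
$$
Almost all factors equal $L(s,\End\pi_v)$. At $s=1$ each factor equals $[W_v,W_v]/(1-q_v^{-n})$. Letting $d\to\infty$ in $n\ZZ$, we get
$$
\int_{\Gamma\backslash G(\A)^0}|\phi|^2=\nu\,q^{n^2(g-1)}\frac{\Delta_q(E)}{1-q^{-1}}\prod_v\frac{[W_v,W_v]}{(1-q_v^{-n})L(1,\End\pi_v)} .
$$
The scalar product of $P_f$ with $\phi$ is $\nu\prod_v\int f_v\overline{W_v}$. This gives the term of $E$. The other cuspidal terms are obtained in the same way, using $n$ consecutive degrees.

In the rest of the spectrum only Eisenstein series induced from cusp forms have Whittaker coefficients. These coefficients are Jacquet integrals. For self-dual measures, the Jacquet integral carries the induced scalar product to $[\ ,\ ]$ (\cite{FLO}, Appendix~A; the proof does not use the characteristic). With Tamagawa measures, neither this identity nor the cuspidal formula contains a power of $q$. So every family contributes a term of the stated form, in which $\omega(E)$ is a bounded multiple of the inverse of the leading coefficient of $L(s,\End E)$ with respect to $1-q^{1-s}$. This inverse is bounded, since $\H^i(X,j_*\End E)$ is pure of weight $i$.
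\end{proof}

\noindent
3.2 Let $h_v$ be the function attached to $V_v$. On the sheaves $E$ unramified outside $S$ define the complex measure
$$
dw=\omega(E)\prod_{v\in S}h_v(\pi_v)L(1,\End\pi_v)\,dE .
$$
By (\ref{hval}), it is supported on the $E$ whose datum is a degeneration of $V$. Each family has total variation $O(1)$, and the family of $E\in\cS_q(V)$ has mass $(1-q^{-1})/\Delta_q(E)$. Write $t_E(x)=\tr(\Fr_x,E)$.

\begin{Pp}\label{geometric}
Let $V$ be terminal, and primitive if $V^2=0$.

\noindent 1) We have $\int dw=q^{d(V)}(1+O(q^{-1}))$.

\noindent 2) Assume also that $g=0$, $V^2=0$, and each $V_x$ is special or has only characters as constituents. Then for $x,y\in X(\Fq)\setminus S$
$$
\int t_E(x)\overline{t_E(y)}\,dw=\delta_{xy}\int dw .
$$
\end{Pp}
\begin{proof}
1) Take $\varphi=1$ at the places of $S$ and basic functions elsewhere. By the Bruhat decomposition, $\cW(f)$ is a sum over the monomial matrices $\gamma\in\Gamma$ of the terms
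$$
\nu^{-1}\int_{(N_\Gamma\cap\gamma^{-1}N_\Gamma\gamma)\backslash N(\A)}f(\gamma u)\psi^{-1}(u)\,du .
$$
A term vanishes unless $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $N\cap\gamma^{-1}N\gamma$. As is well known, this forces $\gamma$ to be block antidiagonal with scalar blocks. The scalar matrices contribute $(q-1)f(1)$, because $V$ is admissible. Any other such $\gamma$ is $c\,w(g')$ with $0<m<n$, $g'\in\GL_m(\A)$ and $c\in\alpha^mK^*$. So the numbers $\kappa_v=-v(c)$ satisfy
\begin{equation}\label{prod}
\sum_v\kappa_v\deg v=m(2-2g).
\end{equation}

Suppose $f_v$ is basic and $f_v(\gamma u)\ne0$. Then $\det\gamma$ is a unit at $v$, and the maximal minors of the last $m$ rows of $\gamma u$ are integral. The leftmost minor has valuation $(n-m)\kappa_v$, so $\kappa_v\ge0$. If $\kappa_v=0$, this minor is a unit, so $\gamma u\in\on{diag}(u_2,g'u_1)G(\cO_v)$, where $u_1,u_2$ are the diagonal blocks of $u$. Then $f_v(\gamma u)$ does not change when $g'$ is multiplied by a scalar unit.

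Compare (\ref{prod}) with 1) of Proposition~\ref{support}. Since $V$ is terminal, $f(\gamma u)\ne0$ forces equality at all places. Then $V^2=0$ and $V_0=\frac mnV$ is a datum. It is not admissible, as $V$ is primitive. So $\prod_x\det V_{0,x}$ is a nontrivial character of $\Fq^*$. Replacing $g'$ by $zg'$, $z\in\Fq^*$, multiplies the term by this character, and these terms cancel.

Thus $\cW(f)=(q-1)f(1)$. It remains to apply (\ref{f1}) and Proposition~\ref{spectral}.

\smallskip\noindent
2) Here $n\ge2$. Use in addition the test functions of the trivial representation with $\varphi=\tr(\cdot)$ at $x$ and $\varphi=\tr(\cdot)^{-}$ at $y$, the latter meaning the trace of the inverse. If $x=y$, use the product of these two polynomials. By orthogonality of characters of $U(n)$, the scalar matrices give the right hand side. The terms with $m<n-1$ cancel as before, by 1) and 3) of Proposition~\ref{support}. For $m=n-1$, its three parts give $\sum_v\kappa_v\deg v\ge2n-1$, which contradicts (\ref{prod}).
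\end{proof}

Say that $V'$ \emph{precedes} $V$ if it has smaller rank, or the same rank and smaller square.

\begin{Cor}\label{mass}
Let $V$ be terminal. Assume that $\#\cS_q(V')=O(q^{d(V')})$ for all $V'$ preceding $V$. Assume that either $V^2=0$ and $V$ is primitive, or $V^2>0$ and $V\cdot E\ne1$ for all irreducible $E$ with $E^2=0$ preceding $V$. Then $w$ has total variation $O(q^{d(V)})$, and
\begin{equation}\label{M}
\sum_{E\in\cS_q(V)}\Delta_q(E)^{-1}=q^{d(V)}(1+O(q^{-1})).
\end{equation}
\end{Cor}
\begin{proof}
A family in the support of $w$ is determined by its underlying geometric local system. Suppose this is not in $\cS_q(V)$. Its distinct constituents $E_j$ precede $V$, and there are finitely many possibilities for their data. Frobenius permutes the $E_j$, and an orbit of length $e$ is determined by one of its members, which is defined over ${\mathbb F}_{q^e}$. So, for fixed data, there are $O(q^{\sum d(E_j)})$ such families. By Lemma~\ref{num} this is $O(q^{d(V)-1})$. Apply 1) of Proposition~\ref{geometric}.
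\end{proof}

Since $\Delta_q(E)=1+O(q^{-1/2})$, formula (\ref{M}) implies $\#\cS_q(V)=q^{d(V)}(1+O(q^{-1/2}))$.

\section{Fourier transform}

4.1 In this section $X=\P^1$. An element $V\in\Lambda$ is determined by $V_\infty$ and the virtual representations $\Phi_x=V_x/V_x^{I_x}$, $x\ne\infty$. These can be prescribed freely, with almost all $\Phi_x$ zero. Laumon's local Fourier transforms \cite{Lau} form an exact autoequivalence of the category of collections $((\Phi_x),V_\infty)$. So they define an automorphism $\cF$ of $\Lambda$. If $V$ is a datum and $V_\infty$ has slopes $s_i$, then
\begin{equation}\label{rank}
\rk\cF V=\sum_{x\ne\infty}a(V_x)+\sum_i\max(0,s_i-1).
\end{equation}
By stationary phase, $\cF$ sends the datum of an irreducible local system to that of its Fourier transform. The only exceptions are the sheaves ${\cal L}_\psi(bx)$, which are exchanged with the roots $J_2-2J_1$ at finite points. All other roots are sent to roots.

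\begin{Lm}\label{isom}
The map $\cF$ preserves $\Lambda_0$ and the form $V\cdot W$. The Fourier transform preserves $\Delta_q$.
\end{Lm}
\begin{proof}
We adapt (\cite{K2}, 3.0.2). Let $\bar\Lambda$ be the Grothendieck group of the collections $((\Phi_x),V_\infty)$. A perverse sheaf on $\A^1$ has a class there, $\Phi_x$ being its vanishing cycles. These classes generate the subgroup defined by the determinant condition. Indeed, punctual sheaves and the Katz--Gabber theorem reduce this to tame characters, and these are handled by sheaves of rank one.

We have $\dim\Hom_I(V,W)=\dim V^I\dim W^I+\dim\Hom_I(V/V^I,W/W^I)$. So the form
$$
V\cdot W+\dim\Hom(V_\infty,W_\infty)+\sum_{x\ne\infty}\dim\Hom(\Phi_x(V),\Phi_x(W))
$$
factors through $\bar\Lambda$, and on perverse sheaves it equals $-\chi(\on{RHom})$. It is therefore $\cF$-invariant on the above subgroup, and so everywhere, the quotient being torsion. The sum of the added terms is also invariant.

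Finally, let ${\cal K}$ be the middle extension of $E$ to $\A^1$. Then $\on{Ext}^1({\cal K},{\cal K})$ is the kernel of a map from $\H^1(U,\End E)$ to a space of weights $\ge2$. So its weight one part is $\H^1(X,j_*\End E)$.
\end{proof}

\noindent
4.2 A \emph{move} is a composition of automorphisms of $\P^1$, twists by local systems of rank one, and $\cF$. Call $V\in\Lambda_0$ \emph{nef} if $V\cdot C\ge0$ for all $C\ne V$ which are roots or data of irreducible local systems with $C^2=-2$. Moves preserve this property. A nonzero nef element is a root or a datum. Terminal data and data of irreducible local systems are nef.

Part 1) below is the argument of Deligne and Arinkin \cite{A}. Lemma~\ref{slope} makes it work for all $p$.

\begin{Pp}\label{reduce}
Let $V$ be a nef datum of rank $n\ge2$. In each of the following cases some move takes $V$ to a datum of smaller positive rank:

\noindent 1) $V$ is not terminal;

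\noindent 2) $V$ is terminal, $V^2=0$, and some $V_x$ that is not special has a constituent of dimension $\ge2$.
\end{Pp}
\begin{proof}
Put $\mu=\sum\mu(V_x)$, and choose constituents $\rho_x$ attaining $\mu(V_x)$. In case 1) we have $\mu<2$. In case 2) we have $\mu=2$ and every constituent attains the minimum, so we may choose the given one.

Suppose some $\rho_x$ has dimension $\ge2$. Take $x=\infty$, using the given point in case 2). By Lemma~\ref{slope}, $\mu(V_\infty)\ge1$, strictly in case 2). So $\mu(V_x)<1$ for $x\ne\infty$, and by the same lemma these $\rho_x$ are characters. Twist so that they become trivial and $\rho_\infty$ becomes minimal. This is possible because tame twists do not affect minimality. By (\ref{rank}) and Lemma~\ref{slope}, $\rk\cF V\le n\mu-n$, strictly in case 2). So $\rk\cF V<n$.

Suppose all $\rho_x$ are characters, so that we are in case 1). The rank one datum $(\rho_x)$ has product $n(\mu-2)<0$ with $V$, hence is not admissible. Choose $\infty$ with $V_\infty$ trivial, and twist so that $\rho_x$ is trivial for $x\ne\infty$. Now $V_\infty$ is the sum of $n$ copies of a nontrivial tame character. So $\cF V$ has rank $n\mu$ and slopes $\le1$ at $\infty$. Its only finite singularity is at $0$, where $\Phi_0=\eta^{\oplus n}$ with $\eta\ne1$ tame. Twist by the Kummer sheaf that cancels $\eta$ and apply $\cF$ again. By (\ref{rank}) the rank becomes $n\mu-n<n$.

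In each step $\cF$ was applied to a nef datum of rank $\ge2$. So the result is not a root, and is therefore a datum.
\end{proof}

\section{Main Theorem}

5.1 The curve $X$ is again arbitrary.

\begin{MTh}
For an admissible datum $V$ of rank $n\ge1$ the following are equivalent.
\begin{itemize}
\item[i)] $V$ is the monodromy of an irreducible local system defined over a finite field.
\item[ii)] Let $E$ be any such irreducible local system with monodromy different from $V$. If $E^2=-2$ then $V\cdot E\ge0$. If $E^2=0$ and $V^2\ge0$ then $V\cdot E\ge2$.
\item[iii)] As $q$ runs through the powers of a suitable $q_0$,
$$
\sum_{E\in\cS_q(V)}\frac1{\det(1-q^{-1}\Fr,\,\H^1(X,j_*\End E))}=q^{d(V)}(1+O(q^{-1})).
$$
\end{itemize}
\end{MTh}

\begin{Rems}
1) For $g\ge2$ condition ii) is empty. For $g=1$ it fails in exactly two cases. Either all $V_x$ are scalar and $V$ is not primitive, or $V$ is a rank one twist of the datum with a single transvection.

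\smallskip\noindent
2) For $g=0$ the proof gives an algorithm. Apply the moves of Proposition~\ref{reduce}. If a negative multiplicity appears, or a rank one local system having negative product with the current datum of rank $\ge2$, there is no solution. If rank one is reached, there is one. A terminal $V$ with $V^2=0$ has a solution if and only if it is primitive. A terminal $V$ with $V^2>0$ has one unless $V\cdot\delta=1$ for an isotropic $\delta$ that has a solution. It is enough to test the finitely many summands $\delta$ of degenerations of $V$.

\smallskip\noindent
3) The necessity of the second inequality in ii) is proved using weights. We make no claim about it for sheaves that cannot be defined over a finite field.
\end{Rems}

\noindent
5.2 We first prove the two nonexistence results.

\begin{Pp}\label{one}
Let $\delta$ be a datum with $\delta^2=0$ that satisfies (\ref{M}). There is no irreducible $E$ with $E^2\ge0$ and $E\cdot\delta=1$.
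\end{Pp}
\begin{proof}
For Weil sheaves of weight zero put
$$
(E,E')=\sum_{x\in X(\Fq)}\tr(\Fr_x,(E\otimes E'^*)^{I_x})=\sum_i(-1)^i\tr(\Fr,\H^i(X,j_*(E\otimes E'^*))).
$$
On sheaves whose data lie in a fixed finite set, this hermitian form is positive semidefinite for large $q$. Indeed, write $E$ at $x$ as a sum of Jordan blocks $\rho\otimes J_a$ tensored with multiplicity spaces of weight zero. Let $m_{\rho,a}$ be the traces of Frobenius on these spaces. The term at $x$ is $\sum_\rho\sum_{a,b}c_{ab}\,m_{\rho,a}\overline{m'_{\rho,b}}$, where
$$
c_{ab}=\sum_{0\le i<\min(a,b)}q^{-i-|a-b|/2}=\delta_{ab}+O(q^{-1/2}).
$$

Distinct members of $\cS_q(\delta)$ are orthogonal, since $\delta^2=0$. For $E'\in\cS_q(\delta)$, Frobenius acts on the plane $\H^1(X,j_*\End E')$ with determinant $q$. So $(E',E')=q\Delta_q(E')$. If $E$ is as in the statement, then $\H^1(X,j_*(E\otimes E'^*))$ is a line of weight one, so $|(E,E')|^2=q$. Bessel's inequality and (\ref{M}) give
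$$
q+1-\tr(\Fr,\H^1(X,j_*\End E))\ \ge\sum_{E'\in\cS_q(\delta)}\Delta_q(E')^{-1}=q+O(1).
$$
Thus the trace is bounded above. But the space is nonzero and pure of weight one, so along a suitable sequence of $q$ the trace is asymptotic to $2d(E)\sqrt q$.
\end{proof}

\begin{Pp}\label{multiple}
Let $\delta$ be terminal and primitive with $\delta^2=0$. Assume $\#\cS_q(V')=O(q^{d(V')})$ for all $V'$ of rank at most $\rk\delta$. Then $\cS(\delta)\ne\emptyset$, and $\cS(k\delta)=\emptyset$ for $k\ge2$.
\end{Pp}
\begin{proof}
The first assertion follows from Corollary~\ref{mass}. Suppose $E_0\in\cS(k\delta)$. Since $\delta^2=0$, we have $g\le1$.

If $g=1$, all $\delta_x$ are scalar. For $E\in\cS(\delta)$ the sheaf $E_0\otimes E^*$ is then unramified. As $\pi_1(X)$ is abelian, it has a smooth subsheaf of rank one. So $E_0$ is a twist of $E$, which contradicts $k\ge2$.

Let $g=0$. Apply to $\delta$ and $E_0$ a move making $\rk\delta$ as small as possible. By Proposition~\ref{reduce}, $\delta$ now satisfies the hypotheses of 2) of Proposition~\ref{geometric}. Let $w$ be its measure. With $x$ running through $X(\Fq)\setminus S$, we get
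$$
\int\Big|\sum_xt_E(x)\overline{t_{E_0}(x)}\Big|^2dw=\sum_x|t_{E_0}(x)|^2\int dw .
$$
The right hand side is asymptotic to $q^2$.

Let $E$ be in the support of $w$. Then $\delta$ is the sum of the constituents $E_j$ of $E$ and of some roots, and $\delta^2=0$. So $\delta\cdot E_j=0$ for all $j$. Since $\rk E_j<\rk E_0$, the sheaf $j_*(E\otimes E_0^*)$ has no cohomology at all. Hence the inner sum on the left is minus the contribution of $S$, which is $O(1)$. By Corollary~\ref{mass} the left hand side is $O(q)$, a contradiction.
\end{proof}

\noindent
5.3 \emph{Proof of Main Theorem.} We show that if $V$ satisfies i) or ii), then it satisfies iii), and it is primitive in case $V^2=0$. We argue by induction on the rank, and then on $V^2$, which is at least $-2n^2$. By the induction hypothesis, $\#\cS_q(V')=O(q^{d(V')})$ for all $V'$ preceding $V$.

Suppose $V$ is not terminal, so that $g=0$. If $n=1$, there is exactly one solution, $d(V)=0$, and iii) is clear. If $n\ge2$, note that $V$ is nef. By Lemma~\ref{isom}, the move of Proposition~\ref{reduce} preserves i), ii), iii) and primitivity. We conclude by induction.

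Suppose $V$ is terminal with $V^2=0$, and write $V=k\delta$ with $\delta$ primitive. If $k\ge2$, Proposition~\ref{multiple} contradicts i). It also provides $E\in\cS(\delta)$ with $V\cdot E=0$, which contradicts ii). So $k=1$, and Corollary~\ref{mass} gives iii).

Suppose $V$ is terminal with $V^2>0$. Let $E$ be irreducible and isotropic, preceding $V$. Its datum satisfies (\ref{M}) by induction. So $V\cdot E\ne1$, either by ii), or by i) and Proposition~\ref{one}. Corollary~\ref{mass} gives iii), and the induction is complete.

Clearly iii) implies i). Finally, assume i), and let $E$ be as in ii). Then $V\cdot E\ge0$ by Sect.~1.2. Let $E^2=0$ and $V^2\ge0$. The datum of $E$ satisfies (\ref{M}), so $V\cdot E\ne1$ by Proposition~\ref{one}. If $V\cdot E=0$, the two data are isotropic and proportional by the index theorem. Both are primitive, so they coincide, which is excluded. Hence $V\cdot E\ge2$. \hfill$\square$

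\appendix
\section{Some constant terms}

For a symmetric Laurent polynomial $\varphi$ in $x_1,\ldots,x_k$ let $\ell_t(\varphi)$ be the constant term of
$$
\varphi(x)\prod_{a<b}\frac{1-x_a/x_b}{1-tx_a/x_b},
$$
expanded in the ratios $x_a/x_b$, $a<b$. It is a polynomial in $t$.

Let $\lambda$ be a partition of $k$ with columns $c_1\ge\ldots\ge c_s$. Let $x$ act on $\mathfrak{gl}_k$ by conjugation, as a diagonal matrix. Put
$$
h_\lambda(x)=\sum_\gp\frac{\det(1-q^{-1}x,\gp)}{\det(1-x,\gn)} .
$$
The sum is over the $S_k$-conjugates $\gp$ of the upper triangular parabolic subalgebra with blocks $c_1,\ldots,c_s$, and $\gn$ is the nilradical of $\gp$. The sum is symmetric and its denominator divides the Vandermonde determinant. So it is a Laurent polynomial.

\begin{lm}\label{values}
Let $x$ consist of strings $z_iq^{(\lambda'_i-1)/2},\ldots,z_iq^{(1-\lambda'_i)/2}$ with $|z_i|=1$, where $\lambda'$ is a partition of $k$. Let $e$ be the nilpotent operator of type $\lambda'$ that lowers each string, and let $\gz$ be its centralizer. Then $h_\lambda(x)=0$ unless $\lambda'\le\lambda$. We have $h_\lambda(x)=O(1)$ uniformly in $q$ and $z$. If $\lambda'=\lambda$ then $h_\lambda(x)=\det(1-q^{-1}x,\gz)$.
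\end{lm}
\begin{proof}
First take the $z_i$ distinct. The term of $\gp$ is nonzero if and only if $x$ has no eigenvalue $q$ on $\gp$, that is, if and only if $e\in\gn$. The Richardson orbit of $\gn$ has type $\lambda$, so this requires $\lambda'\le\lambda$. The map $\on{ad}e:\gp\to\gn$ divides eigenvalues by $q$. So the term equals
$$
\det(1-q^{-1}x,\gz\cap\gp)\,/\det(1-x,\gn/[e,\gp]).
$$
If $\lambda'=\lambda$, there is exactly one such $\gp$, and $[e,\gp]=\gn$, $\gz\subset\gp$.

In general the eigenvalues on $\gz$ have absolute value at most $1$. So the terms are bounded on a fixed open subset of the torus of $z$, on which the $z_i$ stay apart. Since $h_\lambda$ has bounded degree in $z$, it is bounded on the whole torus. The other assertions extend to all $z$ by continuity.
\end{proof}

\begin{lm}\label{vanish}
Let $\varphi$ be a symmetric Laurent polynomial such that in each monomial the negative exponents have sum at least $-\epsilon$. Let $r\in\ZZ$, $t\ge0$, and
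$$
R(x)=x^r\prod_{b=1}^t\frac{x-qy_b}{x-y_b},
$$
expanded in powers of the $y_b$. Assume $\ell_q(h_\lambda\varphi\prod_aR(x_a))\ne0$. Then there are integers $0\le t_j\le c_j$ with $\sum t_j\le t$ and
\begin{equation}\label{deg}
\sum_j(c_j-t_j)(r-t_j)\le\epsilon .
\end{equation}
If $\epsilon=0$ and $t<k$ then $r\le tc_1/k$. Equality with $t>0$ implies that all $c_j$ are equal.
\end{lm}
\begin{proof}
Split $1,\ldots,k$ into consecutive blocks of sizes $c_j$, and write $a\sim b$ for indices in the same block. For any symmetric Laurent polynomial $\xi$, the number $\ell_q(h_\lambda\xi)$ is a fixed multiple of the constant term of $\xi D$, where
$$
D=\prod_{a\ne b,\ a\sim b}(1-x_a/x_b)\prod_{a<b,\ a\not\sim b}\frac{1-x_a/x_b}{1-qx_a/x_b} .
$$
Indeed, this is an identity of rational functions in $q$, so we may assume $0<q<1$. By symmetrization, $\ell_q$ is then a multiple of integration over the unit torus against $\prod_{a\ne b}(1-x_a/x_b)/(1-qx_a/x_b)$. All terms of $h_\lambda$ give the same integral, and the product of the standard term with this density is a constant times $D$. The constants are Laurent polynomials in $q$.

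By homogeneity the quantity in the lemma is a polynomial in the $y_b$, so we may take them generic. It is a multiple of the integral of $\varphi D\prod_aR(x_a)\,dx_a/x_a$ over large circles with $q|x_a|<|x_{a+1}|$. Shrink these circles in turn, starting with $x_1$, to very small ones nested in the same way. Each variable may leave a residue at one of the points $y_b$. If $x_a=y_b$, the numerator of $D$ cancels the pole of the later variables at $y_b$, and the numerator of $R$ cancels their pole at $qy_b$. So no other poles are crossed.

We obtain a sum of terms in which $t_j$ variables of the $j$-th block sit at the points $y_b$, each point being used at most once, and the other variables run over small circles. The factors of $D$ involving two small variables are homogeneous of degree zero. A small variable of the $j$-th block gets order of vanishing $r$ from $R$, order $-1$ from each of the $t_j$ fixed variables of its block, and order $0$ from the other fixed variables. The factor $\varphi$ lowers the total order by at most $\epsilon$. Scale all small circles to zero. The term vanishes unless (\ref{deg}) holds.

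Let $\epsilon=0$ and $t'=\sum t_j\le t<k$. By (\ref{deg}) and the concavity of $\theta(1-\theta)$,
$$
r(k-t')\le\sum_jt_j(c_j-t_j)\le c_1\sum_jc_j\,\frac{t_j}{c_j}\Big(1-\frac{t_j}{c_j}\Big)\le c_1\frac{t'(k-t')}k .
$$
So $r\le t'c_1/k\le tc_1/k$. Equality with $t>0$ forces $t_j/c_j=t/k$ for all $j$, and then $c_j=c_1$.
\end{proof}

\end{document}
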